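\documentclass[a4paper, 12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\title{Minimal actions of free orthogonal quantum groups are dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Pol}{Pol}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
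\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ov}{\overline}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that for every $N\ge 3$, every minimal action of the free orthogonal quantum group $O_N^+$ on a $\mathrm{II}_1$ factor is a dual action. This is a vanishing theorem for the $2$-cohomology of a non-amenable discrete quantum group. It implies that $L^\infty(O_N^+)$ and $L^\infty(U_N^+)$ embed into the free group factor $L(\F_2)$ for all $N\ge 3$, which accounts at once for their weak amenability, Haagerup property, strong solidity and Connes embeddability. The proof is variational and rests on a Hardy inequality for equivariant unitaries.
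\end{abstract}

\maketitle

\section{Introduction}

Since their construction by S. Wang \cite{Wang}, the quantum groups $O_N^+$ and $U_N^+$ have been studied by comparing their von Neumann algebras with free group factors. For $N\ge3$, these algebras are non-amenable $\mathrm{II}_1$ factors \cite{Ban2, VV}. M. Brannan established the Haagerup property \cite{Bra}, and A. Freslon established weak amenability with constant $1$ \cite{Fre}, a result extended to all universal quantum groups in \cite{DFY}. Strong solidity \cite{Iso} and Connes embeddability (see \cite{BCV}) followed. Each of these properties passes from $L(\F_2)$ to its subfactors, yet each needed a proof of its own. An isomorphism with a free group factor cannot be the explanation, because M. Brannan and R. Vergnioux showed that $L^\infty(O_N^+)$ is strongly $1$-bounded \cite{BV}. The question remains whether there is an embedding.

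Embeddings into free group factors are related to a problem about actions. A minimal action of a compact quantum group on a $\mathrm{II}_1$ factor $M$ presents $M$ as a cocycle crossed product of the fixed point algebra, and the action is \emph{dual} when the $2$-cocycle can be removed. For amenable groups, such cocycles vanish on the hyperfinite factor by A. Ocneanu's theorem \cite{Ocn}, and on all $\mathrm{II}_1$ factors by a theorem of S. Popa \cite{PopVC}, which also covers free products of amenable groups amalgamated over a finite subgroup. T. Masuda and R. Tomatsu proved that minimal actions of compact Kac algebras with amenable dual on the hyperfinite $\mathrm{II}_1$ factor are dual \cite{MT}. Following A. Connes and V. Jones \cite{CJ}, it is stressed in \cite{PopVC} that any new group with this vanishing property would yield an embedding into $L(\F_2)$.

We prove that for every $N\ge 3$, \emph{every minimal action of $O_N^+$ on an arbitrary $\mathrm{II}_1$ factor is dual} (Theorem \ref{thm:main}). Consequently, \emph{$L^\infty(O_N^+)$ and $L^\infty(U_N^+)$ embed into $L(\F_2)$} (Theorem \ref{thm:embedding}). The isomorphism theorems recently obtained for free group factors \cite{OAI} and for Fuchsian groups \cite{Shl} concern groups with positive first $\ell^2$-Betti number. That number vanishes for the dual of $O_N^+$ \cite{Ver2}, and our method is different.

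The problem is to find an equivariant unitary matrix $V$ with self-adjoint entries, so we minimize the distance between $V$ and its entrywise adjoint $\ov V$. The linearization of the equation $V=\ov V$ is governed by an operator $\Theta$ which, at an exact solution, is a form of R. Vergnioux's reversing operator \cite{Ver1}, as in \cite{BV}. Instead of inverting this linearization, we move in directions which it almost annihilates and gain at second order. Second order descent of this kind is used for random systems of equations by A. Montanari and E. Subag \cite{MS}. Here the directions are supplied by S. Popa's theorem on free independence in ultrapowers \cite{PopInd}, and the gain comes from an explicit inequality which holds for all $N\ge3$.

The paper is organized as follows. Section \ref{sec:prelim} collects facts about $O_N^+$ and its actions. In Section \ref{sec:hardy}, we reduce equivariant unitaries to $2\times2$ block matrices and prove the inequality just mentioned. In Section \ref{sec:energy}, we deduce that approximate solutions exist. Section \ref{sec:stability} shows that the error of a good approximate solution can be halved by a move which is polynomially small in that error. The main results follow in Section \ref{sec:final}.

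\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

An integer $N\ge3$ is fixed. The letter $C$ and the notation $O(\cdot)$ refer to constants depending only on $N$. Scalar products are linear on the right, $\HS(H,K)$ is the space of Hilbert--Schmidt operators from $H$ to $K$, and $\xi\zeta^*$ is the operator $\langle\zeta,\cdot\rangle\xi$. For a matrix $X=(X_{ij})$, we write $X^t=(X_{ji})$ and $\ov X=(X_{ij}^*)$. If $(M,\tau)$ is a tracial von Neumann algebra, the normalized trace of $M_N(M)$ is also written $\tau$, and $\|\cdot\|_2$ is the associated norm. We denote by $M^\omega$ the tracial ultrapower along a free ultrafilter.

\subsection{The free orthogonal quantum group and its Fock space}

The $*$-algebra $\Pol(O_N^+)$ is universal for the entries of a unitary matrix $u=\ov u$ of size $N$, and $\Delta(u_{ij})=\sum_k u_{ik}\otimes u_{kj}$. Its Haar state is a trace. By \cite{Ban1}, the irreducible representations live on the spaces $H_n\subset(\C^N)^{\otimes n}$ of tensors killed by all contractions of two adjacent legs, and $H_1\otimes H_n\simeq H_{n+1}\oplus H_{n-1}$. Let $\Pi_n$ be the projection onto $H_n$ and set $D_n=\dim H_n$, with $H_{-1}=0$. Define $0<q<1$ by $q+q^{-1}=N$, so that $q\le0.382$ and $q^2\le0.146$, and set
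\[
\ph_n=\frac{D_{n-1}}{D_n},\qquad q_n=\sqrt{\ph_n\ph_{n+1}},\qquad \gamma_n=q_{n+1}^2-q_n^2=\frac{N}{D_{n+1}D_{n+2}}.
\]
Both $\ph_n$ and $q_n$ increase from $0$ to $q$ and are equal to $q+O(q^{2n})$. Since $\gamma_1/q_1^2=1/(N^2-2)$, we have
\begin{equation}\label{eq:gamma}
\gamma_n\le \tfrac17\,q_1^2\,q^{2n-2}\qquad(n\ge1).
\end{equation}

On $\bigoplus_nH_n$, consider the creation operators $\ell_i\xi=\Pi_{n+1}(e_i\otimes\xi)$. Up to scalars, the only intertwiners from $H_1\otimes H_n$ to irreducible representations are $e_i\otimes\xi\mapsto\ell_i\xi$ and $e_i\otimes\xi\mapsto\ell_i^*\xi$. Wenzl's recursion gives the following relations on $H_n$ (see \cite{HN}), the last one for $n\ge1$:
\begin{equation}\label{eq:fock}
\ell_i^*\ell_j+\ph_n\ell_i\ell_j^*=\delta_{ij},\qquad \sum_i\ell_i\ell_i=0,\qquad \sum_i\ell_i^*\ell_i=\ph_{n+1}^{-1},\qquad \sum_i\ell_i\ell_i^*=1.
\end{equation}
All our test vectors will be built from the next lemma.

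\begin{lem}\label{lem:tensors}
There are operators $t_n:H_{n+1}\to H_{n-1}$ and $y_n=y_n^*\in\B(H_{n+1})$, for $n\ge0$, such that $\|t_n\|_{\HS}=q_n$, $\|y_n\|^2_{\HS}=\gamma_n$ and
\begin{equation}\label{eq:t}
t_{n+1}\ell_j+\sqrt{\ph_n}\,\ell_jt_n+\ell_j^*y_n=0.
\end{equation}
Moreover, the operators $\hat t_n=t_n/q_n$, for $n\ge1$, satisfy
\begin{equation}\label{eq:that}
\ell_j^*\hat t_{n+1}=-\sqrt{\ph_{n+2}}\;\hat t_n\ell_j^*.
\end{equation}
\end{lem}

\begin{proof}
Fix a non-zero real symmetric matrix $\theta$ of trace zero, seen as a vector of $H_2$. For $n\ge1$, let $s_n:H_{n+1}\to H_{n-1}$ be the contraction of the last two legs with $\theta$. Then $\ell_j^*s_{n+1}=s_n\ell_j^*$, so that $\|s_{n+1}\|_{\HS}^2=\ph_{n+2}^{-1}\|s_n\|_{\HS}^2$. Set $z_n=\sum_j\ell_js_n\ell_j\in\B(H_n)$. By \eqref{eq:fock},
\[
s_{n+1}\ell_j=\sum_k\ell_ks_n\ell_k^*\ell_j=\ell_js_n-\ph_{n+1}z_n\ell_j^*,
\]
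hence $z_{n+1}=-\ph_{n+1}\sum_j\ell_jz_n\ell_j^*$. As $z_1=\theta$, every $z_n$ is self-adjoint.

Any family $(T_j)$ of operators with values in $H_n$ has the orthogonal decomposition $T_j=\ell_j^*\sum_k\ell_kT_k+\ph_n\ell_j\sum_k\ell_k^*T_k$. In particular,
\[
s_{n+1}\ell_j=\ell_j^*z_{n+1}+\frac{\ph_n}{\ph_{n+2}}\,\ell_js_n,
\]
where the last term is absent if $n=0$. Put $t_0=0$ and $t_n=(-1)^nq_ns_n/\|s_n\|_{\HS}$. We obtain \eqref{eq:that} and \eqref{eq:t}, with $y_n$ a real multiple of $z_{n+1}$. Orthogonality gives $q_{n+1}^2=q_n^2+\|y_n\|_{\HS}^2$.
\end{proof}

\subsection{Minimal actions}

An action of $O_N^+$ on $M$ is a normal unital embedding $\alpha:M\to M\,\ov\otimes\, L^\infty(O_N^+)$ such that $(\alpha\otimes\imath)\alpha=(\imath\otimes\Delta)\alpha$. Its fixed point algebra is denoted $M^\alpha$.

\begin{de}
The action is \emph{minimal} if $(M^\alpha)'\cap M=\C$ and every irreducible representation occurs in $M$. It is \emph{dual} if there is a normal unital embedding $\pi:L^\infty(O_N^+)\to M$ such that $\alpha\circ\pi=(\pi\otimes\imath)\circ\Delta$.
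\end{de}

By the Landstad type theorem of \cite{VVa}, the second condition means that $M$ is the crossed product of $M^\alpha$ by a genuine action of the discrete dual of $O_N^+$, with $\alpha$ the dual action. An action on a $\mathrm{II}_1$ factor preserves the trace, because the average of $\tau$ with respect to the Haar state is again a trace.

We call $X\in M_N(M)$ \emph{equivariant} if $\alpha(X_{ij})=\sum_kX_{kj}\otimes u_{ki}$. If $X$ and $Y$ are equivariant, then so is $\ov X$, and $X^*Y\in M_N(M^\alpha)$. For a trace-preserving action, we can write $L^2(M)=\bigoplus_nH_n\otimes\mathcal L_n$. The map $e_i\otimes\zeta\mapsto X_{ij}\zeta$ is an intertwiner, so that
\begin{equation}\label{eq:wigner}
X_{ij}=\ell_i\otimes X_j^++\ell_i^*\otimes X_j^-,\qquad X_j^\pm:\mathcal L_n\to\mathcal L_{n\pm1}.
\end{equation}

\begin{lem}\label{lem:unitary}
Let $\alpha$ be a minimal action on a $\mathrm{II}_1$ factor $M$. Then there is an equivariant unitary. If there is an equivariant unitary $V$ with $V=\ov V$, then $\alpha$ is dual.
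\end{lem}

\begin{proof}
The space $\XX$ of equivariant matrices is a weakly closed right $M_N(M^\alpha)$-module which is stable under polar decomposition. Take a maximal partial isometry $U\in\XX$. The projections $e=1-U^*U\in M_N(M^\alpha)$ and $f=1-UU^*$ have the same trace, and $f\XX e\subset\XX$ vanishes by maximality. The supremum of the range projections of the elements of $\XX$ commutes with $M^\alpha$, so it is a scalar matrix. It equals $1$, since the entries of a non-zero equivariant column are linearly independent. If $e\ne0$, then $f\XX=0$ because $M_N(M^\alpha)$ is a factor, hence $f=0$, which is absurd. Thus $U$ is unitary.

If $V=\ov V$, then $\pi(u_{ji})=V_{ij}$ defines an equivariant $*$-homomorphism on $\Pol(O_N^+)$. The state $\tau\circ\pi$ is invariant, so it is the Haar state, and $\pi$ extends to $L^\infty(O_N^+)$.
\end{proof}

We will use the following case of \cite[Thm 0.1]{PopInd}.

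\begin{thm}[Popa]\label{thm:popa}
Let $P\subset M$ be $\mathrm{II}_1$ factors with $P'\cap M=\C$. For any separable von Neumann subalgebra of $M^\omega$, there is a diffuse abelian subalgebra of $P^\omega$ which is free from it.
\end{thm}

By iteration, $P^\omega$ contains countable free families of semicircular elements or of Haar unitaries which are free from the given subalgebra.

\section{Block decomposition and Hardy inequality}\label{sec:hardy}

\subsection{Graded unitaries}

Consider a Hilbert space of the form
\[
\H=\bigoplus_{n,m\ge0}\HS(H_m,H_n)\otimes\H_{n,m}.
\]
We refer to $n$ and $m$ as the first and second \emph{levels}.

\begin{de}
A matrix $W\in M_N(\B(\H))$ is \emph{graded} if there are operators $a,b,c,d$ sending $\H_{n,m}$ to $\H_{n+1,m+1}$, $\H_{n+1,m-1}$, $\H_{n-1,m+1}$, $\H_{n-1,m-1}$ respectively, such that for $\rho\in\HS(H_m,H_n)$ and $\xi\in\H_{n,m}$,
\begin{align*}
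W_{ij}(\rho\otimes\xi)={}&\sqrt{\ph_{n+1}}\,\ell_i\rho\ell_j^*\otimes a\xi+\sqrt{\ph_{n+1}\ph_m}\,\ell_i\rho\ell_j\otimes b\xi\\
&+\ell_i^*\rho\ell_j^*\otimes c\xi+\sqrt{\ph_m}\,\ell_i^*\rho\ell_j\otimes d\xi .
\end{align*}
\end{de}

For $\rho\in\HS(H_m,H_n)$, define vectors of $\C^N\otimes\H$ by
\begin{align*}
\In(\rho,\zeta)_j&=\rho\ell_j\otimes\zeta_1+\sqrt{\ph_{m+1}}\,\rho\ell_j^*\otimes\zeta_2, &&\zeta\in\H_{n,m-1}\oplus\H_{n,m+1},\\
\Out(\rho,\zeta)_i&=\sqrt{\ph_{n+1}}\,\ell_i\rho\otimes\zeta_1+\ell_i^*\rho\otimes\zeta_2, &&\zeta\in\H_{n+1,m}\oplus\H_{n-1,m}.
\end{align*}
In both cases we say that $\zeta$ belongs to the \emph{block} $(n,m)$. By \eqref{eq:fock}, each of these formulas identifies $\C^N\otimes\H$ unitarily with the direct sum of the tensor products of $\HS(H_m,H_n)$ with the block $(n,m)$. Moreover,
\[
W\In(\rho,\zeta)=\Out\left(\rho,\begin{pmatrix}a&b\\c&d\end{pmatrix}\zeta\right).
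\]
An operator which acts only on $\zeta$, from either of these decompositions to either of them, will be called a \emph{block operator}. We identify it with its $2\times2$ matrix, whose entries are written with upper indices. For instance, $W^*W'$ is a block operator if $W$ and $W'$ are graded. Taking adjoints in the definition shows that $\ov W$ is graded, and that its entries are given on $\H_{n,m}$ by
\begin{equation}\label{eq:conj}
\ov a=\sqrt{\frac{\ph_{m+1}}{\ph_{n+1}}}\,d^*,\quad \ov b=\frac{c^*}{\sqrt{\ph_{n+1}\ph_m}},\quad \ov c=\sqrt{\ph_n\ph_{m+1}}\,b^*,\quad \ov d=\sqrt{\frac{\ph_n}{\ph_m}}\,a^*.
\end{equation}
At high levels, a graded unitary with $W=\ov W$ thus satisfies the relations of $SU_{-q}(2)$. This is a reflection of the monoidal equivalence of \cite{BDV}.

From now on, $W$ is a graded unitary and $E=1-W^*\ov W$. Given a unit vector $\xi_0\in\H_{0,0}$, we set
\[
\xi_n=a^n\xi_0,\qquad \xi_n'=(d^*)^n\xi_0,\qquad A_n=(\xi_n,0),\qquad B_n=W^*(0,\xi_n')=(c^*\xi'_n,\xi'_{n+1}).
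\]
The vectors $A_n$ and $B_n$ belong to the blocks $(n,n+1)$ and $(n+1,n)$ respectively, and $WA_n=(\xi_{n+1},c\xi_n)$. We also set
\[
\lambda_n=\|c\xi_n\|,\qquad\lambda_n'=\|c^*\xi_n'\|,\qquad\delta_n=\|\xi_n-\xi_n'\|.
\]
These three numbers vanish for $n=0$, and $\|\xi_{n+1}\|^2=\|\xi_n\|^2-\lambda_n^2$.

Let $W^{(n)}=\Pi_nW_1\cdots W_n\Pi_n\in\B(H_n)\otimes\B(\H)$, where $W_k$ acts on the $k$-th copy of $\C^N$. Let $(e_{IJ})$ be the matrix units of a real orthonormal basis of $H_n$. There is no non-zero intertwiner from $H_n$ to $H_k$ for $k<n$, so only creation operators contribute when $W^{(n)}$ is applied to $\xi_0$. Therefore
\begin{equation}\label{eq:tower}
W^{(n)}_{IJ}\xi_0=D_n^{-1/2}e_{IJ}\otimes\xi_n,\qquad \ov W^{(n)}_{IJ}\xi_0=D_n^{-1/2}e_{IJ}\otimes\xi_n'.
\end{equation}
Up to reversing the order of the legs, the entries of $\ov W^{(n)}$ are those of $W^{(n)*}$.

\subsection{The inequality}

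\begin{lem}\label{lem:recursion}
For all $n\ge0$,
\begin{align}
2\re\langle A_n,EA_n\rangle&\ge\|EA_n\|^2-q_n^2\lambda_{n-1}^2,\label{eq:gain}\\
\lambda_{n+1}&\le q_n\lambda_n+q_{n+1}\|E^*A_n\|,\label{eq:loss}\\
\delta_{n+1}&\le\delta_n+\|EA_n\|.\label{eq:delta}
\end{align}
The same holds with $B_n,\lambda_n'$ in place of $A_n,\lambda_n$ and with $E$ and $E^*$ exchanged.
\end{lem}

\begin{proof}
By \eqref{eq:conj}, $\ov WA_n=(d^*\xi_n,q_nb^*\xi_n)$, and unitarity gives $b^*\xi_n=-d^*c\xi_{n-1}$. Thus \eqref{eq:gain} follows from the identity
\begin{equation}\label{eq:E}
E+E^*=E^*E+1-\ov W^*\ov W.
\end{equation}
The second component of $-E^*A_n$ is that of $\ov W^*WA_n$, namely $q_{n+1}^{-1}(c\xi_{n+1}+q_nac\xi_n)$. This gives \eqref{eq:loss}. The first component of $WEA_n$ is $(a-d^*)\xi_n$, and $\xi_{n+1}-\xi'_{n+1}=(a-d^*)\xi_n+d^*(\xi_n-\xi_n')$. This gives \eqref{eq:delta}.

For $B_n$, we use instead $(1-E^*)B_n=(q_nb\xi_n',a\xi_n')$ and $b\xi_n'=-ac^*\xi'_{n-1}$, the fact that the first component of $\ov WB_n$ is $q_{n+1}^{-1}(c^*\xi'_{n+1}+q_nd^*c^*\xi_n')$, and the identity $\xi_{n+1}-\xi'_{n+1}=(a-d^*)\xi_n'+a(\xi_n-\xi_n')$.
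\end{proof}

In the second variation, the terms $\lambda_n^2$ and $\delta_n^2$ will be a cost and the terms $\re\langle A_n,EA_n\rangle$ a gain. The next proposition says that the gain is larger.

\begin{prop}\label{prop:hardy}
Let $(w_n)$ be a finitely supported non-increasing sequence of non-negative numbers. Then
\begin{multline}\label{eq:hardy}
\sum_nw_n\Big[q_{n+1}^2\big(\lambda_n^2-\re\langle A_n,EA_n\rangle\big)+\frac{\gamma_n\delta_n^2}{2}\Big]\\
\le\sum_nw_nq_{n+1}^2\Big[-\frac1{20}\|EA_n\|^2+20\|(E-E^*)A_n\|^2\Big].
\end{multline}
Moreover, with $f_n=\|EA_n\|+\|(E-E^*)A_n\|$,
\begin{equation}\label{eq:cost}
\sum_nw_n(q_{n+1}^2\lambda_n^2+\gamma_n\delta_n^2)\le\sum_nw_nq_{n+1}^2f_n^2.
\end{equation}
The same holds with $B_n,\lambda_n',E^*$ in place of $A_n,\lambda_n,E$.
\end{prop}

\begin{proof}
Set $g_n=\sqrt{w_n}\,q_{n+1}f_n$ and $\mu_n=\sqrt{w_n}\,q_{n+1}\lambda_n$. By \eqref{eq:loss}, $\mu_{n+1}\le q(\mu_n+g_n)$. Hence $\mu_1^2\le q^2g_0^2$ and $\mu_{n+1}^2\le q\mu_n^2+q^2g_n^2/(1-q)$. Summing these inequalities yields
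\[
\Big(1+\frac{q^2}2\Big)\sum_n\mu_n^2\le\Big(1+\frac{q^2}2\Big)\Big[\frac{q^2g_0^2}{1-q}+\frac{q^2}{(1-q)^2}\sum_{n\ge1}g_n^2\Big]\le0.26\,g_0^2+0.411\sum_{n\ge1}g_n^2 .
\]
By \eqref{eq:delta}, $w_nq_1^2\delta_n^2\le n\sum_{k<n}g_k^2$, so that \eqref{eq:gamma} gives
\[
\frac12\sum_nw_n\gamma_n\delta_n^2\le\frac1{14}\sum_kg_k^2\sum_{n>k}nq^{2n-2}\le0.1\,g_0^2+0.027\sum_{n\ge1}g_n^2.
\]
The sum of the two left-hand sides is therefore at most $0.44\sum g_n^2$, which implies \eqref{eq:cost}. By \eqref{eq:gain}, the left-hand side of \eqref{eq:hardy} is at most
\[
\sum_nw_nq_{n+1}^2\big(0.44f_n^2-\tfrac12\|EA_n\|^2\big).
\]
We conclude with $0.44(x+y)^2\le0.45x^2+20y^2$.
\end{proof}

\section{The energy of an equivariant unitary}\label{sec:energy}

For a unitary $V\in M_N(\M)$, where $\M$ is a tracial von Neumann algebra, we set
\[
R=V^*\ov V,\qquad F=1-\re R,\qquad \eta(V)=\|V-\ov V\|_2=\|1-R\|_2,
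\]
and we call $\eta(V)^2$ the \emph{energy} of $V$. Let $\M_V$ be the von Neumann algebra generated by the entries of $V$. For a matrix $h$ with entries in a Hilbert $\M_V$-bimodule, we set
\[
\partial h=Vh+(hV^*)^t,\qquad Q_\kappa(h)=\|\partial h\|^2-\langle h,Fh+hF\rangle+\kappa\|h\|^2.
\]
We write $Q_\kappa\ge0$ if this form is positive for the coarse bimodule $\HS(L^2(\M_V))$.

\begin{lem}\label{lem:variation}
Let $\DD\subset M_N(\M)$ be a von Neumann subalgebra and let $U$ be a unitary such that $U\DD$ is stable under $X\mapsto\ov X$. Let $\kappa\ge0$ and let $V$ minimize $\eta(V)^2+\kappa\|V-U\|_2^2$ among the unitaries of $U\DD$. Assume that there is a matrix $X$ of $N^2$ free standard semicircular elements, free from $\M_V$, such that $X\in\DD$ or $V^*X\in\DD$. Then
\[
\|R-R^*\|\le\kappa,\qquad\|R-R^*\|_2\le\kappa\|V-U\|_2,\qquad Q_\kappa\ge0.
\]
\end{lem}

\begin{proof}
Consider the path $Ve^{ith}$ for $h=h^*\in\DD$. The first derivative of the functional at $0$ is $-4\tau(h\im R)-2\kappa\tau(h\im(V^*U))$. Since $R$ and $V^*U$ belong to $\DD$, we get $2\im R=-\kappa\im(V^*U)$, hence the first two assertions. Half of the second derivative is
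\[
\|Vh+\ov{Vh}\|_2^2-2\tau(Fh^2)+\kappa\re\tau(U^*Vh^2)\le Q_\kappa(h).
\]
As $Q_\kappa(h^*)=Q_\kappa(h)$ for all $h\in\DD$, it follows that $Q_\kappa$ is positive on $L^2(\DD)$.

Let $\mathcal A$ be the $*$-algebra generated by the entries of $V$. In every bimodule, $Q_\kappa$ is the form of one and the same self-adjoint element $T$ of $M_{N^2}(\mathcal A\odot\mathcal A^{\op})$. This element preserves $L^2(\DD)$, because $\partial h=Vh+\ov{Vh^*}$ and $\partial^*Y=V^*Y+\ov Y^*V$. By freeness, the vector $X$ implements a multiple of the trace $\Tr\otimes\tau\otimes\tau$. So does $V^*X$, since left multiplication by $V^*$ is a unitary of the algebra. Hence the distribution of $T$ for this trace is supported in $[0,\infty)$. The trace is faithful on $M_{N^2}(\M_V\,\ov\otimes\,\M_V^{\op})$, so $T$ is positive there.
\end{proof}

We first find approximate solutions in a model with two commuting actions. Let $\Gamma$ be generated by a free standard semicircular family $(X^r_{ij})$, with $r\ge1$ and $1\le i,j\le N$. Its moments are sums over non-crossing pairings \cite{VDN}, so the formulas
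\begin{equation}\label{eq:bi}
\alpha(X_{ij})=\sum_kX_{kj}\otimes u_{ki},\qquad\beta(X_{ij})=\sum_kX_{ik}\otimes u_{kj},
\end{equation}
for $X=X^r$, define commuting trace-preserving actions. We call a matrix \emph{bi-equivariant} if it satisfies \eqref{eq:bi}.

\begin{prop}\label{prop:gaussian}
There are bi-equivariant unitaries in $M_N(\Gamma)$ with arbitrarily small energy.
\end{prop}

\begin{proof}
The space $\XX$ of bi-equivariant matrices is weakly closed and stable under $X\mapsto\ov X$, and $\XX\XX^*\XX\subset\XX$. A full linear matrix evaluated at a free semicircular family has trivial kernel \cite[Thm 1.1]{MSY}. Hence the polar part $U\in\XX$ of $X^1$ is unitary, and $U^*\XX$ is a von Neumann algebra.

Let $V\in M_N(\Gamma^\omega)$ be given by a minimizing sequence of unitaries of $\XX$. If $r_n$ grows fast enough, the entries of $X=(X^{r_n})_n$ are free from $\M_V$. Lemma \ref{lem:variation}, with $\DD=(U^*\XX)^\omega$ and $\kappa=0$, gives $R=R^*$ and $Q_0\ge0$. We have to prove that $F=0$.

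The distribution of $V$ is invariant under \eqref{eq:bi}, so $\M_V$ carries two commuting trace-preserving actions for which $V$ is bi-equivariant. Decompose $L^2(\M_V)=\bigoplus H_n\otimes H_m\otimes\H_{n,m}$ and identify $H_n\otimes H_m$ with $\HS(H_m,H_n)$ by the real structure. Applying \eqref{eq:wigner} to both actions, we see that $V$ is a graded unitary, with $E=F$. We take $\xi_0=1$, so that $\|EA_0\|=\|F\|_2$. By \eqref{eq:tower} and the trace property, $\|\xi_n\|^2=\|\xi'_n\|^2$. We denote this non-increasing sequence by $x_n$.

For $\zeta$ in the block $(n,m)$, let $I_\zeta=\In(\cdot,\zeta)$. This operator acts trivially on $H_n$, and its components are $(I_\zeta)_j=\ell_j^*\otimes\zeta_1+\sqrt{\ph_{m+1}}\,\ell_j\otimes\zeta_2$ on $H_m$. Fix an integer $k\ge1$, put $g_n=\max(1-n/k,0)$ and consider the self-adjoint finite rank operator
\[
h=\sum_{n\ge0}\frac{g_n}{\sqrt{D_n}}\Big(I_{B_{n-1}}t_nI_{A_n}^*+I_{A_n}t_n^*I_{B_{n-1}}^*+I_{A_n}y_nI_{A_n}^*\Big)
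\]
on $\C^N\otimes L^2(\M_V)$, where $t_n$ and $y_n$ act on the second factor. Since $F$ preserves the blocks,
\[
\Tr(Fh^2)=\sum_ng_n^2\Big[(q_n^2x_{n-1}+\gamma_nx_n)\langle A_n,FA_n\rangle+q_n^2x_n\langle B_{n-1},FB_{n-1}\rangle\Big].
\]
We have $(\partial h)_{ij}=(Vh)_{ij}+(Vh)_{ij}^*$, $VA_n=(\xi_{n+1},c\xi_n)$ and $VB_n=(0,\xi_n')$. Thus the part of $(\partial h)_{ij}$ which raises the first level from $n$ to $n+1$ is $D_{n+1}^{-1/2}\ell_i\otimes(Z_j+Z_j'+Z_j'')$, where
\begin{align*}
Z_j&=g_n\,y_n\ell_j\otimes\xi_{n+1}\xi_n^*+\big(g_n\sqrt{\ph_n}\,t_n^*\ell_j^*+g_{n+1}\ell_j^*t_{n+1}^*\big)\otimes\xi_{n+1}(\xi_n')^*,\\
Z_j'&=g_n\,t_n^*\ell_j\otimes\xi_{n+1}(c^*\xi'_{n-1})^*,\\
Z_j''&=g_{n+1}\big((I_{B_n})_jt_{n+1}+(I_{A_{n+1}})_jy_{n+1}\big)(c\xi_{n+1})^*.
\end{align*}
These operators are supported on the second levels $n$, $n-2$ and $n+2$, so they are orthogonal. By \eqref{eq:t},
\[
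Z_j=g_{n+1}\,y_n\ell_j\otimes\xi_{n+1}(\xi_n-\xi_n')^*+O(g_n-g_{n+1}).
\]
Recall that $\sum_i\|\ell_i\|_{\HS}^2=D_{n+1}$ on $H_n$ and that $\sum\sqrt{\gamma_n}<\infty$. We obtain
\[
\tfrac12\|\partial h\|^2=\sum_n\Big[g_n^2(q_n^2x_{n-1}+\gamma_nx_n)\lambda_n^2+g_{n+1}^2\big(q_{n+1}^2x_{n+2}\lambda_n'^{\,2}+x_{n+1}\gamma_n\delta_n^2\big)\Big]+O(1/k).
\]
Set $w_n=g_n^2(q_n^2x_{n-1}+\gamma_nx_n)/q_{n+1}^2$ and $w_n'=g_{n+1}^2x_{n+1}$. Then $w_0=1$, and $w_n$ lies between $g_n^2x_n$ and $g_n^2x_{n-1}$ for $n\ge1$. So both sequences are non-increasing and $w_n'\le w_n$. Applying \eqref{eq:hardy} to $(A_n)$ with the weights $w_n$ and to $(B_n)$ with the weights $w_n'$, we get
\[
0\le\tfrac12Q_0(h)=\tfrac12\|\partial h\|^2-\Tr(Fh^2)\le-\frac{q_1^2}{20}\|F\|_2^2+O(1/k).
\]
Letting $k\to\infty$ gives $F=0$.
\end{proof}

\begin{cor}\label{cor:approx}
For any minimal action on a $\mathrm{II}_1$ factor $M$, there are equivariant unitaries in $M_N(M)$ with arbitrarily small energy.
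\end{cor}

\begin{proof}
Set $P=M^\alpha$ and let $U$ be an equivariant unitary. The real or the imaginary part of its first column is a non-zero equivariant column $(x_i)$ with self-adjoint entries. By invariance of the trace, $\tau(x_i)=0$ and, after rescaling, $\tau(x_ix_j)=\delta_{ij}$. Theorem \ref{thm:popa} provides free Haar unitaries $v_{r,j,l}\in P^\omega$ which are free from the $x_i$. The equivariant matrices with entries
\[
\frac1{\sqrt k}\sum_{l=1}^kv_{r,j,l}\,x_i\,v_{r,j,l}^*
\]
are uniformly bounded, and they converge in distribution to $(X^r_{ij})$ by the free central limit theorem \cite{VDN}. A diagonal argument gives a trace-preserving embedding $\Gamma\to M^\omega$ which intertwines the first action on $\Gamma$ with the ultrapower of $\alpha$. The image of a bi-equivariant unitary is $UZ$ for some unitary $Z\in M_N(P^\omega)$. It remains to lift $Z$ to a sequence of unitaries of $M_N(P)$.
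\end{proof}

\section{Stability of approximate solutions}\label{sec:stability}

To reach an exact solution in $M$ itself, we will apply Lemma \ref{lem:variation} with a parameter $\kappa$ much larger than the energy. What we need is the following statement.

\begin{prop}\label{prop:stability}
There is $\kappa_0>0$, depending only on $N$, with the following property. If $0<\kappa<\kappa_0$, then no equivariant unitary $V$, for any trace-preserving action on $\M_V$, satisfies, with $\eta=\eta(V)$,
\[
\tfrac12\kappa^{13/25}\le\eta\le\kappa^{13/25},\qquad\|R-R^*\|\le\kappa,\qquad\|R-R^*\|_2\le2\sqrt\kappa\,\eta,\qquad Q_\kappa\ge0.
\]
\end{prop}

Throughout this section, we assume that $V$ satisfies these conditions and that $\kappa$ is sufficiently small. We set
\[
\M=\M_V,\qquad P=\M^\alpha,\qquad\ep=\|1-R\|,\qquad k=\lceil\kappa^{-1/2}\rceil.
\]
We first use the Hardy inequality to show that $\ep$ is small. We then exhibit two vectors which are almost null for $Q_\kappa$, but whose pairing is too large for the Cauchy--Schwarz inequality.

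\subsection{A graded unitary on the coarse bimodule}

Let $\NN=\M\,\ov\otimes\,\M^{\op}$ act on $\H=\HS(L^2(\M))=L^2(\NN)$. Define unitaries $L,K,W\in M_N(\NN)$ by
\[
L_{il}=V_{il}\otimes1,\qquad K_{lj}=1\otimes V_{jl}^{\op},\qquad W=LK,
\]
so that $W_{ij}Y=\sum_lV_{il}YV_{jl}$. By \eqref{eq:wigner}, $W$ is graded, with $\H_{n,m}=\HS(\mathcal L_m,\mathcal L_n)$. Define $G_1,G_2\in M_N(\NN)$ by
\[
(G_1)_{ij}=(1-R)_{ij}\otimes1,\qquad(G_2)_{ij}=1\otimes(1-R)^{\op}_{ji},
\]
and put $E_i=K^*G_iK$ and $F_i=\re E_i$. These are block operators, since $\ov LK=L(1-G_1)K$ and $L\ov K=L(1-G_2)K$ are graded. As $\ov W=\ov L\,\ov K$,
\begin{equation}\label{eq:E12}
E=E_1+E_2-E_1E_2,\qquad\|E\|\le C\ep,\qquad\|E\|_2\le C\eta.
\end{equation}

We let $M_N(\NN)$ act on $\psi\in M_N(\H)$ through the rows $\psi_l=(\psi_{lj})_j$, and we define a unitary $\Theta$ by
\[
(\Theta\psi)_{il}=-(W\psi_l)_i.
\]
Under the unitary change of variables $h=(\psi V)^tV=-V^*(\Theta\psi)V$, we have $\partial h=(\psi-\Theta\psi)V$, and the form becomes
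\begin{equation}\label{eq:Q}
Q_\kappa(\psi)=\|\psi-\Theta\psi\|^2-\langle\psi,F_1\psi\rangle-\langle\Theta\psi,F_2\Theta\psi\rangle+\kappa\|\psi\|^2.
\end{equation}
By \eqref{eq:E12}, the sum $\langle\psi,F_1\psi\rangle+\langle\Theta\psi,F_2\Theta\psi\rangle$ differs from $\re\langle\psi,E\psi\rangle$ by at most
\begin{equation}\label{eq:potential}
\|E_1^*\psi\|\,\|E_2\psi\|+\|\psi-\Theta\psi\|\big(\|F_2\psi\|+\|F_2\Theta\psi\|\big).
\end{equation}

\subsection{Mean square estimates}

For $z\in\NN$ and $\xi\in\H_{n,m}$, let $[z]_\xi^2$ be the mean of $\|z(\rho\otimes\xi)\|^2$ over an orthonormal basis $(\rho)$ of $\HS(H_m,H_n)$. For a block operator $Z\in M_N(\NN)$ and $s,t\in\{1,2\}$, we have
\begin{equation}\label{eq:mean}
[z]_{Z^{st}\xi}\le C\max_{i,j}\,[zZ_{ij}]_\xi,\qquad\text{in particular}\qquad\|Z^{st}\xi\|\le C\max_{i,j}\,[Z_{ij}]_\xi.
\end{equation}
Indeed, $\C^N\otimes\HS(H_m,H_n)\otimes\xi$ is the orthogonal sum of the spaces obtained by placing $\xi$ in the first or in the second slot of a block, and their dimensions, when non-zero, are comparable with $D_nD_m$. Moreover, by \eqref{eq:fock}, the mean over $\rho$ of $\sum_i\|z\Out(\rho,\zeta)_i\|^2$ is $[z]^2_{\zeta_1}+[z]^2_{\zeta_2}$, and the same holds for $\In$.

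For $Y\in\B((\C^N)^{\otimes n})\otimes\NN$, write $|Y|^2=D_n^{-1}(\Tr\otimes\tau)(Y^*Y)$. If $\xi_0=\zeta\otimes1$ with $\zeta\in P$, then \eqref{eq:tower} gives
\begin{equation}\label{eq:meantower}
[z]_{\xi_n}=|zW^{(n)}\xi_0|,\qquad[z]_{\xi_n'}=|zW^{(n)*}\xi_0|.
\end{equation}

\begin{lem}\label{lem:mean}
\begin{enumerate}
\item If $\xi_0=1$, then $\|Z^{st}\xi_n\|\le C\|Z\|_2$ for every block operator $Z\in M_N(\NN)$, and $\lambda_n\le C\eta$.
\item If $\xi_0=\zeta\otimes1$ with $\zeta\in P$ and $\|\zeta\|_2=1$, then for all $z\in1\otimes\M^{\op}$,
\[
[z]^2_{\xi_n}\le\|z\|_2^2+Cn\eta^2\|z\|^2,\qquad[z]_{\xi_n'}\le\|z\|_2+Cn\eta\|z\|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $W^{(n)}$ is a contraction, $|zW^{(n)}|\le\|z\|_2$. We apply \eqref{eq:mean} and then \eqref{eq:loss}. It follows in particular that $1-|W^{(n)}|^2\le Cn\eta^2$.

(2) We have $W_1\cdots W_n=\mathbb L\mathbb K$, where $\mathbb L=L_1\cdots L_n$ and $\mathbb K=K_1\cdots K_n$. Since $z$ commutes with $\Pi_n$ and $\mathbb L$,
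\[
[z]^2_{\xi_n}\le|z\mathbb K\Pi_n\xi_0|^2=|z\mathbb K\Pi_n|^2=|zW^{(n)}|^2+|z(1-\Pi_n)\mathbb L\mathbb K\Pi_n|^2.
\]
The last term is at most $\|z\|^2(1-|W^{(n)}|^2)$, which proves the first estimate.

Next, $[z]_{\xi_n'}\le|z\mathbb K^*\mathbb L^*\Pi_n\xi_0|$. Identify $\H$ with $L^2(\M)\otimes L^2(\M)$. The $D_n$ columns of $\mathbb L^*\Pi_n\xi_0$ are unit vectors of the form $v\otimes1$. The entry $(K^*)_{jl}$ is right multiplication by $V_{jl}^*$ on the second factor. Let $\tilde K$ be the unitary whose $(j,l)$ entry is \emph{left} multiplication by $V_{jl}$ on that factor. Its entries commute with $\NN$, and $\|(K^*-\tilde K)(v\otimes1)\|\le C\eta\|v\|$. Replacing the factors one at a time, we see that $\mathbb K^*(v\otimes1)$ is within $Cn\eta$ of $\tilde K_1\cdots\tilde K_n(v\otimes1)$. The image of the latter vector under $z$ has norm $\|z\|_2$.
\end{proof}

\subsection{The operator norm of the error}

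\begin{lem}\label{lem:norm}
We have $\ep\le C\kappa^{1/8}$. Moreover, for $n\le k/2$ and $\zeta\in P$,
\begin{equation}\label{eq:survival}
|W^{(n)}(\zeta\otimes1)|^2\ge(1-C\kappa^{1/4})\|\zeta\|_2^2.
\end{equation}
\end{lem}

\begin{proof}
Take $\xi_0=\zeta\otimes1$ with $\|\zeta\|_2=1$. Set $k'=\lceil\kappa^{-1/4}\rceil$, $g_n=\max(1-n/k,0)$ and $g_n'=\max(1-n/k',0)$, and define
\[
\psi_l=\sum_{n\ge0}g_n\In(t_{n+1}\ell_l,A_n)-g_n'\In(\ell_l^*t_{n+1}^*,B_n).
\]
The summands lie in distinct blocks, and $\sum_l\|t_{n+1}\ell_l\|^2_{\HS}=q_{n+1}^2$. By \eqref{eq:t}, $(\psi-\Theta\psi)_{il}$ is the sum over $n$ of
\begin{multline*}
\ell_i^*y_n\ell_l\otimes(g_n'\xi_n'-g_n\xi_n)+g_n\,\ell_i^*t_{n+1}\ell_l\otimes c\xi_n-g_n'\,\ell_i^*t_{n+1}^*\ell_l\otimes c^*\xi_n'\\
+(g_{n-1}-g_n)\sqrt{\ph_n}\,\ell_it_n\ell_l\otimes\xi_n-(g'_{n-1}-g_n')\sqrt{\ph_n}\,\ell_i^*t_n^*\ell_l^*\otimes\xi_n'.
\end{multline*}
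The second and third terms are at the levels $(n-1,n+1)$ and $(n+1,n-1)$, and the others at the levels $(n,n)$. Since $0\le g_n-g_n'\le n/k'$ and $\gamma_n$ decays exponentially,
\begin{equation}\label{eq:kinetic}
\|\psi-\Theta\psi\|^2\le\sum_n\Big[q_{n+1}^2\big(g_n^2\lambda_n^2+g_n'^{\,2}\lambda_n'^{\,2}\big)+g_n'^{\,2}\gamma_n\delta_n^2\Big]+\frac C{k'}.
\end{equation}

Set $\Sigma=\|E\psi\|$ and $r^2=\kappa^{1/4}+\ep^2\eta^2/\kappa$. Let $Z$ be one of $E_2$, $E_1E_2$ and their adjoints. Each entry of $Z$ is a sum of boundedly many tensors $x\otimes y^{\op}$ with $\|x\|\le C$, $\|y\|\le C\ep$ and $\|y\|_2\le C\eta$. This remains true after multiplication by an entry of $W$ or of $W^*$. The entries of $\Theta\psi$ only involve the vectors $\xi_{n+1}$, $c\xi_n$ for $n<k$ and $\xi_n'$ for $n<k'$, and contributions whose indices differ by more than $2$ are orthogonal. Therefore \eqref{eq:mean} and Lemma \ref{lem:mean} give
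\[
\|Z\psi\|^2+\|F_2\Theta\psi\|^2\le C\big(k\eta^2+\ep^2\eta^2(k^2+k'^{\,3})\big)\le Cr^2.
\]
We also have $\|E_1-E_1^*\|\le\kappa$ and $\kappa\|\psi\|^2\le C\sqrt\kappa\le Cr^2$. Hence
\[
\|(E-E^*)\psi\|\le Cr,\qquad\|E_1\psi\|+\|E_1^*\psi\|\le2\Sigma+Cr.
\]
Now apply Proposition \ref{prop:hardy} with the weights $g_n^2$ and $g_n'^{\,2}$. Together with \eqref{eq:kinetic}, it yields
\[
\|\psi-\Theta\psi\|\le C(\Sigma+r),\qquad\|\psi-\Theta\psi\|^2-\re\langle\psi,E\psi\rangle\le-\frac{\Sigma^2}{40}+Cr^2.
\]
By \eqref{eq:Q} and \eqref{eq:potential}, $0\le Q_\kappa(\psi)\le-\Sigma^2/40+Cr(\Sigma+r)$. Thus $\Sigma\le Cr$.

Since $K$ is unitary and commutes with $\xi_0$, we have $\|E_1A_0\|=\|(1-R)\zeta\|_2$. So $\|(1-R)\zeta\|_2\le C\|E_1\psi\|\le Cr$. The entries of $R$ belong to $P$, so taking the supremum over $\zeta$ gives $\ep\le Cr$. As $\eta^2/\kappa\le\kappa^{1/25}$ is small, we conclude that $\ep$ and $r$ are $O(\kappa^{1/8})$. Finally, for $n\le k/2$, \eqref{eq:cost} gives $1-\|\xi_n\|^2=\sum_{j<n}\lambda_j^2\le Cr^2$, which is \eqref{eq:survival}.
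\end{proof}

From now on, $\xi_0=1$. We check that the vectors $A_n$ detect the error.

\begin{lem}\label{lem:lower}
If $n+1\le k/2$, then $\|EA_n\|\ge\eta/2$.
\end{lem}

\begin{proof}
We let $M_N(\NN)$ act on the first leg of $(\C^N)^{\otimes(n+1)}$. Set $T=(1\otimes W^{(n)})\Pi_{n+1}$. By \eqref{eq:tower}, $|T|=\|\xi_n\|$ and $|ET|=\|EA_n\|$. Since $\Pi_{n+1}WT=W^{(n+1)}$, we have $|T-W^*W^{(n+1)}|=\lambda_n\le C\eta$. With $Y=(G_1+G_2)L^*$, this gives
\[
\|EA_n\|=|YW^{(n+1)}|+O(\ep\eta).
\]
Put $X=G_2L^*$ and $\Omega=\Pi_{n+1}-W^{(n+1)}W^{(n+1)*}\ge0$. The flip $x\otimes y^{\op}\mapsto y\otimes x^{\op}$ is a trace-preserving anti-automorphism of $\NN$. It sends $W_{ij}$ to $W_{ji}$ and the entries of $G_2$ into $P\otimes1$. So \eqref{eq:survival} shows that each entry $z$ of $G_2$ satisfies
\[
|z\Omega^{1/2}|^2=\|z\|_2^2-|zW^{(n+1)}|^2\le C\kappa^{1/4}\eta^2.
\]
These entries commute with those of $L$, hence $|X\Omega^{1/2}|\le C\kappa^{1/8}\eta$. The partial trace of $\Pi_{n+1}$ over the last $n$ legs is scalar. Therefore $|Y\Omega^{1/2}|\le2\eta$, $|XW^{(n+1)}|\le\eta$, and for the scalar product associated with $|\cdot|$,
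\[
\langle XW^{(n+1)},YW^{(n+1)}\rangle=\tau(X^*Y)+O(\kappa^{1/8}\eta^2)=\eta^2+\tau(G_2^*G_1)+O(\kappa^{1/8}\eta^2).
\]
Let $m=(\imath\otimes\tau)(1-R)\in M_N(\C)$, so that $|\tau(G_2^*G_1)|\le\|m\|_2^2$. The trace property gives $(\imath\otimes\tau)(R^*R)=1$, hence $m+m^*=(\imath\otimes\tau)((1-R)^*(1-R))=O(\eta^2)$. Also $m-m^*=O(\sqrt\kappa\,\eta)$. Thus $\tau(G_2^*G_1)=O(\kappa\eta^2)$, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stability}}

Set $s=\kappa^{1/16}$, so that
\begin{equation}\label{eq:small}
\ep\le Cs^2,\qquad\|E-E^*\|_2+\|E^*E\|_2+\|E-F_1-F_2\|_2\le Cs^2\eta.
\end{equation}
All the vectors below have both levels at least $k/9$. There, replacing $\ph_n$ and $q_n$ by $q$, and $y_n$ by $0$, causes errors $O(q^{k/9})$ in operator norm. They are smaller than any power of $\kappa$, whereas $\eta\ge\kappa$, so we absorb them into the other error terms without further mention. With this convention, \eqref{eq:conj} reads
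\[
\ov W=\begin{pmatrix}d^*&q^{-1}c^*\\qb^*&a^*\end{pmatrix},\qquad W-\ov W=\begin{pmatrix}x&-q^{-1}y^*\\y&-x^*\end{pmatrix},\qquad x=a-d^*,\quad y=c-qb^*,
\]
and $\|x\|,\|y\|\le Cs^2$.

\medskip\noindent\emph{Step 1: a reduction of $\Theta$.} Let $\phi=(\phi_{11},\phi_{21},\phi_{12},\phi_{22})$ be such that $(\phi_{11},\phi_{21})$ lies in the sum of the blocks $(n,n+1)$ and $(\phi_{12},\phi_{22})$ lies in the sum of the blocks $(n-2,n+1)$. We identify $\phi$ with the element of $M_N(\H)$ whose $l$-th row is
\[
\sum_n\In\big(\sqrt{\ph_n}\,\ell_l\hat t_n,(\phi_{11},\phi_{21})_n\big)+\In\big(\ell_l^*\hat t_n,(\phi_{12},\phi_{22})_n\big).
\]
This identification is isometric, and $E$, $F_1$, $F_2$ act separately on the two pairs. By \eqref{eq:t} and \eqref{eq:that},
\[
-\sqrt{\ph_n}\,\ell_l\hat t_n=\hat t_{n+1}\ell_l+O(q^n),\qquad-\ell_l^*\hat t_n=\sqrt{\ph_{n+1}}\,\hat t_{n-1}\ell_l^*.
\]
Inserting this in the definition of $\Theta$, we find that $\phi'=\Theta\phi$ is given by
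\begin{equation}\label{eq:Theta}
(\phi'_{11},\phi'_{12})=W(\phi_{11},\phi_{21}),\qquad(\phi'_{21},\phi'_{22})=W(\phi_{12},\phi_{22}).
\end{equation}

\medskip\noindent\emph{Step 2: the first vector.} Choose real numbers $g_n$, supported in $[k/8,3k/8]$, with $\sum g_n^2=1$ and $\sum(g_{n+1}-g_n)^2\le C\kappa$. Set $\xi=\sum g_n\xi_n$ and $\psi=(\xi,0,0,0)$. Then $\psi-\Theta\psi=((1-a)\xi,0,-c\xi,0)$. By Lemma \ref{lem:mean} and the orthogonality of different levels,
\begin{equation}\label{eq:psi}
\|\psi-\Theta\psi\|\le C\sqrt\kappa,\qquad\|E_i\psi\|+\|E_i^*\psi\|\le C\eta,\qquad\|F_2(\psi-\Theta\psi)\|\le Cs^2\eta.
\end{equation}
By \eqref{eq:gain}, $\re\langle\psi,E\psi\rangle\ge-C\eta^2$. Hence \eqref{eq:Q} and \eqref{eq:potential} give
\begin{equation}\label{eq:Qpsi}
Q_\kappa(\psi)\le C\kappa.
\end{equation}

\medskip\noindent\emph{Step 3: the vector $E\psi$.} Set $v=x\xi$ and $w=y\xi$, so that $WE(\xi,0)=(v,w)$. By Lemmas \ref{lem:mean} and \ref{lem:lower}, the norm of this pair lies between $\eta/2$ and $C\eta$. Unitarity gives
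\[
b\xi_{n+1}=bx\xi_n-qab\xi_n-ay^*\xi_n,\qquad d\xi_n=\xi_{n-1}-c^*c\xi_{n-1}-x^*\xi_n.
\]
The first identity implies $\|b\xi_{n+1}\|\le q\|b\xi_n\|+C\eta$ for $n\ge k/9$, hence $\|b\xi_n\|\le C\eta$ for $n\ge k/8$. So, on the support of $g$,
\[
W(\xi_n,0)=(\xi_{n+1},0)+O(\eta),\qquad W(0,\xi_n)=(0,\xi_{n-1})+O(\eta).
\]
Let us write $\approx$ for equality up to $O(s^2\eta)$. We apply $(W-\ov W)^*$, which has norm $O(s^2)$, and sum against $g_n$. A shift of the index $n$ only costs $O(\sqrt\kappa\,\eta)$. Since $E^*=(W-\ov W)^*W$, we obtain from \eqref{eq:small} and Lemma \ref{lem:mean}
\[
E(\xi,0)\approx E^*(\xi,0)\approx(x^*\xi,-q^{-1}w),\qquad E(0,\xi)\approx E^*(0,\xi)\approx(y^*\xi,-v).
\]
On the other hand,
\[
(\ov W^*\ov W)^{11}+q^2(\ov W^*\ov W)^{22}=dd^*+cc^*+q^2(bb^*+aa^*)=1+q^2.
\]
By \eqref{eq:E} and \eqref{eq:small}, this gives $(E^{11}+q^2E^{22})\xi\approx0$, that is to say $x^*\xi\approx q^2v$. Therefore
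\begin{equation}\label{eq:harmonic}
E(\xi,0)\approx(q^2v,-q^{-1}w),\qquad bw\approx-q(1-q^2a)v,
\end{equation}
the second relation being obtained by applying $W$ to the first one. In particular, $\|w\|\ge C^{-1}\eta$.

\medskip\noindent\emph{Step 4: the second vector.} Set $\vartheta=1-s$, $S=(1-\vartheta a)^{-1}$ and $S'=(1-\vartheta d^*)^{-1}$. These operators do not lower the levels and have norm at most $1/s$. Define $\phi$ by
\[
\phi_{11}=Sbw,\qquad\phi_{21}=w,\qquad\phi_{12}=c\phi_{11}+dw,\qquad\phi_{22}=S'b^*w.
\]
Since $aa^*+bb^*\le1$,
\[
Sbb^*S^*\le S(1-\vartheta^2aa^*)S^*=S+S^*-1\le2/s.
\]
The same argument applies to $S'b^*$, so $\|\phi\|\le C\eta/\sqrt s$. We have
\begin{align*}
W(\phi_{11},\phi_{21})-(\phi_{11},\phi_{12})&=(s\,a\phi_{11},\,0),\\
W^*(\phi_{21},\phi_{22})-(\phi_{12},\phi_{22})&=\big(x^*w+(c^*S'b^*-cSb)w,\ s\,d^*\phi_{22}\big).
\end{align*}
Up to $O(s^2)$ in operator norm, the unitarity of $W$ gives $b^*a=-qab^*$, $bd^*=-qab$ and $b^*b=bb^*$. Hence $b^*S=(1+\vartheta qa)^{-1}b^*+O(s)$ and $bS'=(1+\vartheta qa)^{-1}b+O(s)$. So both $cSb$ and $c^*S'b^*$ are equal to $q(1+\vartheta qa)^{-1}b^*b+O(s)$. By \eqref{eq:Theta}, \eqref{eq:Q} and \eqref{eq:small},
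\begin{equation}\label{eq:Qphi}
\|\phi-\Theta\phi\|\le C\sqrt s\,\eta,\qquad Q_\kappa(\phi)\le Cs\eta^2.
\end{equation}

\medskip\noindent\emph{Step 5: the pairing.} By \eqref{eq:harmonic},
\[
\langle\phi,E\psi\rangle=-q^3\langle S(1-q^2a)v,v\rangle-q^{-1}\|w\|^2+O(s\eta^2).
\]
The operator $S(1-q^2a)=q^2/\vartheta+(1-q^2/\vartheta)S$ has positive real part, because $a$ is a contraction. Thus
\[
|\langle\phi,E\psi\rangle|\ge C^{-1}\eta^2.
\]
On the other hand, $Q_\kappa$ is positive, so \eqref{eq:Qpsi} and \eqref{eq:Qphi} bound the associated sesquilinear form at $(\phi,\psi)$ by $C\sqrt{s\kappa}\,\eta$. The same bound holds for $\langle\phi-\Theta\phi,\psi-\Theta\psi\rangle$ and for $\kappa\langle\phi,\psi\rangle$. By \eqref{eq:Q}, it therefore holds for
\[
\langle\phi,F_1\psi\rangle+\langle\Theta\phi,F_2\Theta\psi\rangle.
\]
By \eqref{eq:small}, \eqref{eq:psi} and \eqref{eq:Qphi}, this quantity is $\langle\phi,E\psi\rangle+O(\sqrt s\,\eta^2)$. We conclude that $\eta\le C\sqrt{s\kappa}=C\kappa^{17/32}$. Since $17/32>13/25$, this contradicts the lower bound on $\eta$ when $\kappa$ is small. \qed

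\section{Dual actions and embeddings into free group factors}\label{sec:final}

We can now combine the two preceding sections.

\begin{thm}\label{thm:main}
Let $N\ge3$. Every minimal action of $O_N^+$ on a $\mathrm{II}_1$ factor is dual.
\end{thm}

\begin{proof}
Let $\alpha$ be a minimal action on $M$ and set $P=M^\alpha$. Let $U\in M_N(M)$ be an equivariant unitary such that $\kappa=\eta(U)^{25/13}$ satisfies $0<\kappa<\kappa_0$. The functional $\eta(V)^2+\kappa\|V-U\|_2^2$ has the same infimum on the unitaries of $UM_N(P)$ and on those of $UM_N(P^\omega)$. A minimizing sequence thus defines a minimizer $V\in UM_N(P^\omega)$. Comparing with $U$, we get
\[
\eta(V)\le\eta(U),\qquad\|V-U\|_2\le\eta(U)/\sqrt\kappa=\eta(U)^{1/26}.
\]
By Theorem \ref{thm:popa}, Lemma \ref{lem:variation} applies with $\DD=M_N(P^\omega)$. Hence $\|R-R^*\|\le\kappa$, $\|R-R^*\|_2\le\sqrt\kappa\,\eta(U)$ and $Q_\kappa\ge0$. The distribution of $V$ is invariant, so $\M_V$ carries a trace-preserving action for which $V$ is equivariant. Proposition \ref{prop:stability} now forces $\eta(V)<\eta(U)/2$. A suitable term of the minimizing sequence is therefore an equivariant unitary $U'\in M_N(M)$ with
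\[
\eta(U')\le\tfrac12\eta(U),\qquad\|U'-U\|_2\le2\eta(U)^{1/26}.
\]
Corollary \ref{cor:approx} provides a starting point for this procedure. Iterating it, we either reach energy $0$ or obtain a sequence of equivariant unitaries which is Cauchy for $\|\cdot\|_2$ and whose energy tends to $0$. In both cases there is an equivariant unitary $V\in M_N(M)$ with $V=\ov V$, and Lemma \ref{lem:unitary} concludes the proof.
\end{proof}

\begin{rem}
The equivariant columns form a $P$-bimodule. The columns of $V$ are a basis of it which is orthonormal both for the right scalar product $\sum_ix_i^*y_i$ and for the left scalar product $\sum_ix_iy_i^*$. The action of the discrete dual on $P$ is given by $x\mapsto V^*(1\otimes x)V$.
\end{rem}

\begin{thm}\label{thm:embedding}
For every $N\ge3$, the factors $L^\infty(O_N^+)$ and $L^\infty(U_N^+)$ admit trace-preserving embeddings into $L(\F_2)$.
\end{thm}

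\begin{proof}
Let $M\simeq L(\F_{N+2})$ be generated by a free semicircular family $s_1,\dots,s_{N+2}$. Let $O_N^+$ act by $\alpha(s_i)=\sum_{k\le N}s_k\otimes u_{ki}$ for $i\le N$, and trivially on the last two generators. These two generate a diffuse factor which is a free factor of $M$, so it has trivial relative commutant. Every irreducible representation occurs in the full Fock space $L^2(M)$. The action is therefore minimal, and Theorem \ref{thm:main} gives $L^\infty(O_N^+)\subset L(\F_{N+2})\subset L(\F_2)$.

By \cite[Thm 1]{Ban2}, $L^\infty(U_N^+)$ embeds into the tracial free product $L(\mathbb Z)\ast L^\infty(O_N^+)$, hence into $L(\F_3)\subset L(\F_2)$.
\end{proof}

This gives a common proof of the properties recalled in the introduction. The Haagerup property, the weak* completely contractive approximation property, Connes embeddability and strong solidity \cite{OP} all hold for $L(\F_2)$ and pass to subfactors. Here are two further consequences.

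\begin{cor}
Let $N\ge3$.
\begin{enumerate}
\item In $L^\infty(O_N^+)$ and in $L^\infty(U_N^+)$, every diffuse amenable subalgebra is contained in a unique maximal amenable subalgebra.
\item $L^\infty(O_N^+)$ is a non-amenable subfactor of $L(\F_2)$ which is not isomorphic to any interpolated free group factor.
\end{enumerate}
\end{cor}

\begin{proof}
The property in (1) holds for $L(\F_2)$ by the solution of the Peterson--Thom conjecture \cite{Hay, BC, BoC}, and it passes to subalgebras. Assertion (2) follows from the non-amenability \cite{VV} and the strong $1$-boundedness \cite{BV} of $L^\infty(O_N^+)$.
\end{proof}

We end with two questions which are not settled here. First, does $L^\infty(O^+(F))$ embed with expectation into a free Araki--Woods factor when $F$ is not unitary? The numerical part of Proposition \ref{prop:hardy} only requires $q+q^{-1}\ge3$, but Sections \ref{sec:energy} and \ref{sec:stability} use the trace throughout. Second, is $L^\infty(U_N^+)$ isomorphic to a free group factor for $N\ge3$, as it is for $N=2$ by \cite{Ban2}? Our construction does not describe the position of the subfactor in $L(\F_2)$, and in particular does not say whether it has a free complement.

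\end{document}
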